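\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\ind}{\mathbf1}
\newcommand{\wto}{\rightharpoonup}

\title{Rigidity and soliton resolution at arbitrary mass for the inhomogeneous NLS: every power in a generic medium}
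\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the inhomogeneous nonlinear Schr\"odinger equation
$i\partial_tu+\Delta u+k(x)|u|^pu=0$ in dimensions $d\ge3$, with a decaying and possibly singular coefficient $k$. We find a residual set of coefficients such that, for all short-range energy-subcritical powers $p$ at once, every nonradiating solution is a standing wave. It follows that every forward-global solution which is bounded in $H^1$ is asymptotically the sum of a free wave and a modulated standing wave. There is no smallness, symmetry or spectral assumption, and the nonlinearity need not be smooth. The mass-critical power is included, with positive coefficients equal to $|x|^{-b}$ on any prescribed ball. For mass-subcritical powers the result covers all $H^1$ data. The main new ingredient is an induction in which small bumps of the coefficient produce an infinite family of Hardy-space constraints on the solution.
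\end{abstract}

\section{Introduction}\label{sec:intro}

We consider the inhomogeneous nonlinear Schr\"odinger equation
\begin{equation}\label{eq:inls}
i\partial_tu+\Delta u+k(x)|u|^pu=0,\qquad u(0)=u_0\in H^1(\R^d).
\end{equation}
The coefficient $k$ is real and satisfies $|k|\le Cw$, where
\[
w(x)=|x|^{-b}\quad(|x|\le1),\qquad w(x)=|x|^{-\beta}\quad(|x|>1).
\]
Throughout the paper,
\begin{equation}\label{eq:range}
d\ge3,\qquad 0\le b<2,\qquad \beta>0,\qquad 0<p<\frac{4-2b}{d-2},\qquad \beta+\frac{dp}2>1 .
\end{equation}
The upper bound on $p$ is energy subcriticality, and the last inequality is a short-range condition. The model case is the mass-critical equation, $k=|x|^{-b}$ and $p=\frac{4-2b}d$. We are interested in the long-time behavior of solutions of arbitrary mass.

\begin{definition}[Solution]
A \emph{solution} on an interval $I$ is a weakly continuous function $u:I\to H^1$ that satisfies \eqref{eq:inls} in the sense of distributions. It is \emph{bounded} if $\sup_{t\in I}\|u(t)\|_{H^1}<\infty$.
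\end{definition}

By \cite[Theorem 4.3.1]{Caz} (see also \cite{GS08}), each $u_0\in H^1$ generates a unique maximal solution. It is continuous in $H^1$, its $H^1$ norm diverges at any finite endpoint of its lifespan, and it conserves
\[
M(u)=\int|u|^2\dd x,\qquad E(u)=\frac12\int|\nabla u|^2\dd x-\frac1{p+2}\int k|u|^{p+2}\dd x .
\]

\begin{definition}[Standing waves and nonradiating solutions]
A \emph{standing wave} is a solution $e^{i\omega t}\phi(x)$ with $\omega\in\R$. Its \emph{profile} $\phi\in H^1(\R^d;\C)$, which may be zero, solves $\Delta\phi+k|\phi|^p\phi=\omega\phi$. A bounded solution $U$ on $\R$ is \emph{nonradiating} if $e^{-it\Delta}U(t)\wto0$ in $L^2$ as $t\to\pm\infty$.
\end{definition}

Every bounded solution on $\R$ whose orbit is precompact in $L^2$ is nonradiating. This includes any time-periodic or quasi-periodic breather.

We first recall what is known for the mass-critical model, whose ground state we denote by $Q$. Below the mass $M(Q)$, solutions are global \cite{G12} and scatter \cite{LMZ25}. At the mass $M(Q)$, Combet and Genoud \cite{CG16} classified finite-time blowup. Liu \cite{L26} recently proved that a forward-global $H^1$ solution of this mass either scatters or is a standing wave, provided that $d\ge3$ and $\frac12<b<\min\{2,d/2\}$. The corresponding results for $b=0$ are in \cite{M93,KLVZ09,D23}. These rigidity arguments use the variational characterization of $Q$, which gives no information at large mass.

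For large data, the soliton resolution conjecture predicts that a bounded solution splits into standing waves and radiation; see \cite{S06,T07}. The compactness half of this problem is well developed. Tao \cite{T04,T07} split bounded solutions of the homogeneous equation into a free wave and a localized remainder. Liu and Soffer \cite{LS25} and Soffer and Wu \cite{SW23} treated general localized interactions, and a recent account is in \cite{HJW26}. These works do not identify the remainder. As explained in \cite{T07}, one has to rule out breathers, which are expected not to exist for most equations.

Komech conjectured that attraction to standing waves holds for generic $U(1)$-invariant equations; see \cite{K16}. Komech and Komech \cite{KK07} proved it for a Klein--Gordon field coupled to a nonlinear oscillator. They showed that limit solutions have compact time spectrum and then applied the Titchmarsh convolution theorem. For Schr\"odinger equations the spectrum is only confined to a half-line, and this case is posed as an open problem in \cite{KK08}. Comech \cite{C19} treated Schr\"odinger equations with polynomial and certain algebraic nonlinearities, assuming that the spectrum is compact. Sigal \cite{Si93} showed that certain periodic and quasi-periodic solutions do not survive generic perturbations of the equation.

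We prove the missing rigidity statement for \eqref{eq:inls}, keeping the pure power and perturbing only the coefficient. Write $\|k\|_w=\|k/w\|_{L^\infty}$.

\begin{definition}[Admissible class]\label{def:adm}
Let $X$ be a Fr\'echet space of real functions on which $\|\cdot\|_w$ is a continuous norm. A closed set $\K\subset X$ is \emph{admissible} if the $k\in\K$ with the following property are dense in $\K$. The support of $k$ is compact, and there is an open ball $D$, with closure in the unbounded component of $\R^d\setminus(\supp k\cup\{0\})$, such that $k+\chi\in\K$ for every smooth $\chi\ge0$ supported in $\overline D$.
\end{definition}

Examples are the real Schwartz space, the smooth real functions supported in a fixed closed ball, and
\[
X_{b,\beta}=\bigl\{|x|^{-b}a:\ a\in C^\infty(\R^d;\R),\ \langle x\rangle^{\beta-b}\partial^\alpha a(x)\to0\text{ as }|x|\to\infty\text{ for all }\alpha\bigr\},
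\]
with the seminorms $\|\langle x\rangle^{\beta-b}\partial^\alpha a\|_\infty$. For each $R>0$, the subset
\[
\K_R=\{|x|^{-b}a\in X_{b,\beta}:\ a\ge0,\ a=1\text{ on }|x|\le R\}
\]
is also admissible. It contains $|x|^{-b}$ when $\beta<b$.

Our main results are the following.

\begin{theorem}[Rigidity of nonradiating solutions]\label{thm:rigidity}
Let $\K$ be admissible. There is a dense $G_\delta$ set $\K^*\subset\K$ such that, for every $k\in\K^*$ and every $p$ satisfying \eqref{eq:range}, every nonradiating solution of \eqref{eq:inls} is a standing wave.
\end{theorem}

\begin{theorem}[Soliton resolution]\label{thm:resolution}
Assume \eqref{eq:range}, let $k\in\K^*$, and let $u$ be a bounded solution on $[0,\infty)$. There exist $u_+\in H^1$ and standing-wave profiles $\phi(t)$, bounded in $H^1$, such that
\[
u(t)=e^{it\Delta}u_++\phi(t)+\varepsilon(t)
\]
and the following hold as $t\to\infty$.
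\begin{enumerate}
\item $\|\varepsilon(t)\|_{L^q}\to0$ for all $2<q<\frac{2d}{d-2}$.
\item If $\beta>\frac12$ and $\beta+\frac{dp}2>\frac32$, then $\|\nabla\varepsilon(t)\|_{L^2}\to0$ and $E(\phi(t))=E(u)-\frac12\|\nabla u_+\|_{L^2}^2$.
\item If, in addition to the hypotheses of \textup{(ii)}, $d\ge5$ and $\beta+\frac{dp}2>2$, then $\|\varepsilon(t)\|_{H^1}\to0$ and $M(\phi(t))=M(u)-M(u_+)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Genericity is meant in the sense of Baire category, and the theorems do not decide the case of the single coefficient $|x|^{-b}$. We prove convergence to the set of standing waves, not to one fixed profile. Outside case (iii) we do not exclude that some mass escapes at zero frequency.
\end{remark}

Below the mass-critical power, the boundedness assumption is automatic.

\begin{corollary}[All data for mass-subcritical powers]\label{cor:sub}
Assume \eqref{eq:range} and $p<\frac{4-2b}d$, and let $k\in\K^*$. For every $u_0\in H^1$ the solution is global and satisfies the conclusions of Theorem \ref{thm:resolution} in both time directions.
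\end{corollary}

At the mass-critical power we obtain a counterpart of the classification in \cite{L26} with no restriction on the mass.

\begin{corollary}[The mass-critical power]\label{cor:crit}
Let $d\ge3$, $0<b<2$, $p=\frac{4-2b}d$ and $R>0$. There are smooth, bounded, strictly positive functions $a$, equal to $1$ on $|x|\le R$ and arbitrarily close to $1$ in $C^\infty_{\rm loc}$, with the following property. For $k=|x|^{-b}a$, every maximal solution of \eqref{eq:inls} satisfies exactly one of these alternatives forward in time:
\begin{enumerate}
\item It blows up in finite time.
\item It is global and unbounded in $H^1$.
\item It is global and bounded, and resolves as in Theorem \ref{thm:resolution}\textup{(i)}. If $b>\frac12$, the error also tends to zero in $\dot H^1$.
\end{enumerate}
\end{corollary}

\subsection{Outline of the proof of the main theorem}

Nonradiating solutions with a given $H^1$ bound form a compact family. The coefficients that admit one at a definite distance from the standing waves therefore form a closed set. We show that this set has no interior.

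If it had an interior point, it would have one with compact support. For such a coefficient, an argument in the spirit of Rellich's uniqueness theorem \cite{R43} shows that $t\mapsto U(t,x)$ belongs to the Hardy space $H^\infty_+$ of the upper half-plane for every exterior point $x$. This half-line condition is all that the linear theory provides. However, $H^\infty_+$ is an algebra, so it also contains $U^{N+1}$ for every $N$.

Now add to $k$ a bump of radius $\rho$ and height $\rho^m$ at an exterior point $x_0$. Near the bump,
\[
U(t,x_0+\rho y)=\text{smooth function}+c\rho^{m+2}|y|^{2-d}\,|q|^pq+\dots,\qquad q(t)=U(t,x_0).
\]
The profile $|y|^{2-d}$ is not a polynomial, so the second term can be separated from the first, although it is much smaller. Consequently, if $H(U)\in H^\infty_+$ around the bump and $H$ is smooth enough, then in the limit $\rho\to0$ the derivative of $H$ in the direction $|q|^pq$ also belongs to $H^\infty_+$. Induction gives
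\[
q^{N+1}|q|^{np}\in H^\infty_+\qquad(n=0,1,2,\dots).
\]
The factor $q^{N+1}$ makes these functions of class $C^N$ in $q$, with $N$ independent of $n$. This is what allows us to treat non-smooth powers and solutions with zeros.

The Weierstrass theorem and the F. and M. Riesz theorem now show that $|q|$ is constant. One more bump shows that the phase is linear in time, and unique continuation extends this to all of space. That irregular features of a medium force radiation is familiar in linear scattering \cite{BPS14}.

To deduce Theorem \ref{thm:resolution}, we construct the radiation and the limit solutions as in \cite{T07}. Convergence in the energy norm follows from an incoming/outgoing decomposition and a frequency-decay estimate modelled on those of \cite{L26}.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains notation and basic estimates. Section \ref{sec:compact} treats compactness. In Section \ref{sec:exterior} we study nonradiating solutions outside the support of the coefficient, and in Section \ref{sec:bumps} we carry out the induction. Section \ref{sec:kinetic} localizes the kinetic energy. The main results are proved in Section \ref{sec:main}.

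\section{Preliminaries}\label{sec:prelim}

\subsection{Some notation}

We set $2^*=\frac{2d}{d-2}$, $2_*=\frac{2d}{d+2}$, $f(z)=|z|^pz$ and $D_t=-i\partial_t$. Equation \eqref{eq:inls} becomes
\[
(D_t-\Delta)u=kf(u).
\]
We write $\theta(D_t)$ for the Fourier multiplier in time with symbol $\theta$. The Littlewood--Paley projection $P_\nu$ has its symbol supported in $\nu/2\le|\xi|\le2\nu$, and $P_{\le\nu}$ is the corresponding low-frequency projection. A function is \emph{static} if it does not depend on $t$.

\subsection{Nonlinear estimates}

\begin{lemma}\label{lem:nonlinear}
Let $r>1$ satisfy
\begin{equation}\label{eq:r}
\frac bd+\frac{p+1}{2^*}<\frac1r<\frac\beta d+\frac{p+1}2 .
\end{equation}
Then $\|wf(g)\|_{L^r}\lesssim\|g\|_{H^1}^{p+1}$. If $g_n\wto g$ in $H^1$ and $p_n\to p$, then $w|g_n|^{p_n}g_n\to wf(g)$ in $L^r$.
\end{lemma}

\begin{proof}
Write $\frac1r=\frac1\ell+\frac{p+1}s$ with $2<s<2^*$. By \eqref{eq:r}, one choice of $s$ gives $w\in L^\ell(|x|\le1)$, and another gives $w\in L^\ell(|x|>1)$ with $\ell<\infty$. H\"older's inequality proves the bound, and shows that the tails over $|x|>R$ are uniformly small. With the Rellich--Kondrachov theorem this gives the convergence when $p_n=p$.

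In general, choose $p_-<p<p_+$ satisfying \eqref{eq:r}. For large $n$ we have $|g_n|^{p_n+1}\le|g_n|^{p_-+1}+|g_n|^{p_++1}$, and the claim follows from the generalized dominated convergence theorem.
\end{proof}

By \eqref{eq:range}, the exponent $r=2_*$ satisfies \eqref{eq:r}, and $p+2<2^*$. We can therefore fix $1<r_0<2_*<r_1<2$ satisfying \eqref{eq:r} and $r_1'>p+2$. Put
\[
Y=L^{r_0}\cap L^{r_1},\qquad Z=L^{r_0'}+L^{r_1'},\qquad a_j=d\Bigl(\frac1{r_j}-\frac12\Bigr).
\]
Then $a_1<1<a_0$, $Y\subset H^{-1}$ and $Z\subset L^{r_1'}_{\rm loc}$.

The range of $p$ in \eqref{eq:range} is a countable union of compact intervals $\mathcal P$, on each of which the same $r_0,r_1$ can be used. In Sections \ref{sec:compact}--\ref{sec:bumps} we fix such an interval, and each solution may have its own power $p\in\mathcal P$. All constants are uniform in $p$. Whenever we pass to a limit of solutions, we also assume that their powers converge. We suppress this in the notation.

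\subsection{Duhamel operators and Strichartz estimates}

The dispersive estimate gives
\begin{equation}\label{eq:disp}
\|e^{i\tau\Delta}g\|_Z\lesssim\min\{|\tau|^{-a_0},|\tau|^{-a_1}\}\|g\|_Y ,
\end{equation}
and the right side is integrable in $\tau$. Hence
\[
\G_\pm G(t)=\pm i\int_0^\infty e^{\pm i\tau\Delta}G(t\mp\tau)\dd\tau
\]
defines bounded operators $L^\infty_tY\to L^\infty_tZ$, and $(D_t-\Delta)\G_\pm G=G$. If $G\in C_c^\infty(\R^d)$ is static, then $\G_+G$ is the Newton potential $(-\Delta)^{-1}G$. Indeed, their difference is harmonic and lies in $Z+L^{2^*}$.

Suppose that $z\in L^\infty_tL^2$ solves $(D_t-\Delta)z=G\in L^\infty_tY$. Duhamel's formula shows that
\begin{equation}\label{eq:reduced}
z=\G_\pm G\quad\Longleftrightarrow\quad e^{-it\Delta}z(t)\wto0\ \text{ as }t\to\mp\infty .
\end{equation}

For an interval $I$, let $\mathsf S(I)=L^\infty_tL^2\cap L^2_tL^{2^*}$ and $\mathsf N(I)=L^1_tL^2+L^2_tL^{2_*}$ on $I\times\R^d$. The Strichartz estimates \cite{KT98} state that
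\[
\|z\|_{\mathsf S(I)}\lesssim\|z(t_0)\|_{L^2}+\|(D_t-\Delta)z\|_{\mathsf N(I)}\qquad(t_0\in I).
\]

\subsection{The Hardy space}

Let $H^\infty_+$ be the space of $q\in L^\infty(\R)$ such that $\theta(D_t)q=0$ for all $\theta\in C_c^\infty((-\infty,0))$. These are the boundary values of bounded holomorphic functions in the upper half-plane. The space $H^\infty_+$ is an algebra and is closed under bounded pointwise convergence. By the F. and M. Riesz theorem, an element that vanishes on a set of positive measure is zero. See \cite[Chapter II]{Gar}.

\section{Compactness of nonradiating solutions}\label{sec:compact}

In this section we show that nonradiating solutions are stable under weak limits, and that they describe the local behavior of any bounded solution at large times.

\begin{lemma}\label{lem:compact}
Suppose that $\|k_n-k\|_w\to0$, and let $U_n$ be nonradiating solutions for $k_n$ with $\|U_n\|_{L^\infty_tH^1}\le L$. Along a subsequence, $U_n(t)\wto U(t)$ in $H^1$ for every $t$, where $U$ is a nonradiating solution for $k$ with $\|U\|_{L^\infty_tH^1}\le L$.
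\end{lemma}

\begin{proof}
The functions $\partial_tU_n$ are bounded in $L^\infty_tH^{-1}$, so the Arzel\`a--Ascoli theorem provides the subsequence. By Lemma \ref{lem:nonlinear}, $k_nf(U_n(t))\to kf(U(t))$ in $Y$ for every $t$, with a uniform bound. By \eqref{eq:disp} and dominated convergence, the identities $U_n=\G_\pm(k_nf(U_n))$ pass to the limit. Now apply \eqref{eq:reduced}.
\end{proof}

\begin{proposition}[Radiation and limit solutions]\label{prop:limits}
Let $u$ be a bounded solution on $[0,\infty)$. Then $e^{-it\Delta}u(t)$ converges weakly in $H^1$ to some $u_+$ as $t\to\infty$. Put $v(t)=u(t)-e^{it\Delta}u_+$. Every sequence $t_n\to\infty$ has a subsequence along which
\[
v(t_n)\to U(0)\quad\text{weakly in }H^1\text{ and strongly in }L^q,\quad 2<q<2^*,
\]
where $U$ is a nonradiating solution.
\end{proposition}

\begin{proof}
Let $F=kf(u)$. By \eqref{eq:disp}, $\int_0^\infty e^{-is\Delta}F(s)\dd s$ converges in $Z$. Since $u$ is bounded in $H^1$, the weak limit $u_+$ exists, and
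\begin{equation}\label{eq:v}
v(t)=\G_-F(t)=e^{it\Delta}v(0)+i\int_0^te^{i\tau\Delta}F(t-\tau)\dd\tau .
\end{equation}
As in Lemma \ref{lem:compact}, along a subsequence $u(t_n+t)\wto U(t)$ in $H^1$ and $F(t_n+t)\to kf(U(t))$ in $Y$ for all $t\in\R$. Free waves tend weakly to zero, so $v(t_n+t)\wto U(t)$. Passing to the limit in \eqref{eq:v} gives $U=\G_\pm(kf(U))$, so $U$ is nonradiating.

The first formula in \eqref{eq:v} also gives $v(t_n)\to U(0)$ in $Z$, and hence in measure. The sequence is bounded in $L^2\cap L^{2^*}$, so it converges in $L^q$.
\end{proof}

\section{Nonradiating solutions in the exterior region}\label{sec:exterior}

Throughout this section $k$ has compact support, and $\Omega_k$ is the unbounded component of $\R^d\setminus\supp k$.

\subsection{One-sided time spectrum}

Let $O\subset\R^d$ be open and $W\in L^\infty_tL^1_{\rm loc}(O)$. We call $W$ \emph{free} on $O$ if $(D_t-\Delta)W=0$ on $\R\times O$. We call it \emph{one-sided} on $O$ if $\theta(D_t)W=0$ on $\R\times O$ for all $\theta\in C_c^\infty((-\infty,0))$.

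\begin{lemma}\label{lem:smooth}
\begin{enumerate}
\item If $W$ is free on $O$ and $\theta\in C_c^\infty(\R)$, then $\theta(D_t)W(t,\cdot)$ is real-analytic in $O$.
\item If $W$ is free and one-sided on $B(x_0,2r)$, then $W$ is smooth on $\R\times B(x_0,r)$. There it satisfies $W(\cdot,x)\in H^\infty_+$ and
\[
|\partial_t^j\partial_x^\alpha W|\lesssim_{j,\alpha}r^{-d-2j-|\alpha|}\|W\|_{L^\infty_tL^1(B(x_0,2r))}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W_\theta=\theta(D_t)W$. By Bernstein's inequality, $D_t^jW_\theta$ grows at most geometrically in $j$. Therefore the series
\[
\cos(s\sqrt{D_t})W_\theta=\sum_{j\ge0}\frac{(-s^2)^j}{(2j)!}D_t^jW_\theta
\]
converges. For each $t$ its sum is harmonic in $(x,s)\in O\times\R$. This proves (i).

For (ii) we may take $r=1$ by scaling. Let $\eta(y,s)$ be a smooth radial function of integral one, supported in the unit ball of $\R^{d+1}$. Let $\chi$ be smooth, equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$. Then
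\[
\psi(\omega,y)=\chi(\omega)\int\eta(y,s)\cos(s\sqrt\omega)\dd s
\]
is a Schwartz function supported in $|y|\le1$. The mean value property of harmonic functions and one-sidedness give
\[
W_\theta(\cdot,x)=\int\psi(D_t,y)W_\theta(\cdot,x+y)\dd y .
\]
Letting $\theta\to1$, we see that $W$ equals its spacetime convolution with a fixed Schwartz function supported in $|y|\le1$.
\end{proof}

\begin{proposition}\label{prop:onesided}
Every nonradiating solution $U$ is free and one-sided on $\Omega_k$.
\end{proposition}

\begin{proof}
Only one-sidedness needs proof. Let $\supp k\subset B(0,R)$, $g\in C_c^\infty((R,\infty))$ and $\theta\in C_c^\infty((-\infty,0))$. Let $S$ be a spherical harmonic of degree $\ell$. For $\omega<0$, solve
\[
\omega h-\partial_r^2h-\frac{d-1}r\partial_rh+\frac{\ell(\ell+d-2)}{r^2}h=g,\qquad h(\omega,r)=0\ \text{ for }r\le R,
\]
and define
\[
\psi(t,x)=S(x/|x|)\int e^{i\omega t}\theta(\omega)h(\omega,|x|)\dd\omega,\qquad \check\theta(t)=\int e^{i\omega t}\theta(\omega)\dd\omega .
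\]
For large $r$, the function $r^{d/2-1}h$ is a combination of the two Hankel functions of order $\ell+\frac d2-1$ and argument $\sqrt{-\omega}\,r$, with coefficients smooth in $\omega$. These functions are $e^{\pm i\sqrt{-\omega}r}$ times symbols. Integration by parts in $\omega$ therefore shows that $\psi\in C^1(\R;\mathcal S(\R^d))$.

We have $(D_t-\Delta)\psi=\check\theta gS\in L^1_tL^2$, so $e^{-it\Delta}\psi(t)$ converges strongly in $L^2$ as $t\to\pm\infty$. Since $U$ is nonradiating, $\langle U(t),\psi(t)\rangle\to0$ in both directions. The supports of $k$ and $\psi$ are disjoint, so
\[
\frac{\mathrm d}{\mathrm dt}\langle U,\psi\rangle=-i\langle U,\check\theta gS\rangle .
\]
Hence $\int\langle U,\check\theta gS\rangle\dd t=0$. As $g$, $S$ and $\theta$ are arbitrary, $U$ is one-sided on $\{|x|>R\}$. Lemma \ref{lem:smooth}(i) extends this to the connected set $\Omega_k$.
\end{proof}

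In particular, $U$ is smooth on $\R\times\Omega_k$. The bounds on its derivatives depend only on its mass and on the distance to $\supp k$. Thus the convergence in Lemma \ref{lem:compact} is bounded and pointwise, with all derivatives, at every point that has a neighborhood contained in $\Omega_{k_n}$ for all large $n$. We use this fact without further comment.

\subsection{Unique continuation}

The next proof uses a Carleman estimate of the type found in \cite{KS88,IK04}.

\begin{proposition}\label{prop:uc}
Let $U$ be a nonradiating solution, and let $O\subset\Omega_k$ be open and nonempty. If $U=e^{i\omega t}\phi(x)$ on $\R\times O$ for some $\omega\in\R$, then $U$ is a standing wave.
\end{proposition}

\begin{proof}
Fix $h\in\R$ and let $z(t)=U(t+h)-e^{i\omega h}U(t)$. By Lemma \ref{lem:smooth}(i), $z=0$ on $\R\times\Omega_k$, so $z$ is supported in a fixed ball. Moreover, $G=(D_t-\Delta)z$ satisfies
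\[
|G|\lesssim A|z|,\qquad A=|k|\bigl(|U(t+h)|^p+|U(t)|^p\bigr).
\]
Since $\frac bd+\frac p{2^*}<\frac2d$ and $k$ has compact support, $A\in L^\infty_tL^r$ for some $r\in(\frac d2,\frac{d+1}2)$. Define $q\in(2,2^*)$ by $1-\frac2q=\frac1r$.

For $\lambda>0$, the functions $z_\lambda=e^{\lambda x_1}z$ and $G_\lambda=e^{\lambda x_1}G$ have bounded spatial Fourier transforms, and
\[
\partial_t\widehat z_\lambda=\bigl(2\lambda\xi_1-i(|\xi|^2-\lambda^2)\bigr)\widehat z_\lambda+i\widehat G_\lambda .
\]
For $\xi_1\ne0$ this equation has exactly one bounded solution. Thus $z_\lambda(t)=\int_\R T_\tau G_\lambda(t-\tau)\dd\tau$, where $T_\tau$ is the multiplier with symbol
\[
i\operatorname{sgn}(\tau)\,\ind_{\tau\xi_1<0}\,e^{-i\tau(|\xi|^2-\lambda^2)-2\lambda|\tau\xi_1|}.
\]
Clearly $\|T_\tau\|_{L^2\to L^2}\le1$. In the kernel of $T_\tau$, the $\xi_1$ integral is $O(|\tau|^{-1/2})$ by van der Corput's lemma and $O((\lambda|\tau|)^{-1})$ by absolute integration. The other variables contribute $|\tau|^{-(d-1)/2}$. Interpolation gives
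\[
\|T_\tau\|_{L^{q'}\to L^q}\lesssim|\tau|^{-\frac d{2r}}\bigl(1+\lambda|\tau|^{1/2}\bigr)^{-\frac1r}.
\]
By the choice of $r$, the right side has integral $C\lambda^{d/r-2}$. Hence
\[
\|z_\lambda\|_{L^\infty_tL^q}\lesssim\lambda^{d/r-2}\|A\|_{L^\infty_tL^r}\|z_\lambda\|_{L^\infty_tL^q}<\infty .
\]
Taking $\lambda$ large gives $z=0$. Since $h$ is arbitrary, $U(t)=e^{i\omega t}U(0)$.
\end{proof}

\section{Small bumps and rigidity}\label{sec:bumps}

In this section we add small bumps to a compactly supported coefficient and study the limit in which they disappear.

\subsection{The field of a small bump}

Fix a smooth radial function $\kappa$ that is positive in the open unit ball and zero outside it. Let $k$ have compact support, let $x_1,\dots,x_J\in\Omega_k\setminus\{0\}$ be distinct, and let $m\ge d+3$ be an integer. Put
\begin{equation}\label{eq:krho}
k_\rho(x)=k(x)+\rho^m\sum_{i=1}^J\kappa\Bigl(\frac{x-x_i}\rho\Bigr),\qquad\delta=\rho^{m+2}.
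\end{equation}
Choose $r>0$ so that the balls $\overline B(x_i,2r)$ are disjoint and contained in $\Omega_k\setminus\{0\}$, and take $\rho<r/4$. Removing disjoint closed balls does not disconnect $\Omega_k$, so
\[
\Omega_{k_\rho}=\Omega_k\setminus\bigcup_i\overline B(x_i,\rho).
\]

Along a sequence $\rho\to0$, let $U_\rho$ be nonradiating solutions for $k_\rho$, bounded in $L^\infty_tH^1$, that converge to $U$ as in Lemma \ref{lem:compact}. Let $x_0$ be one of the points $x_i$, and use the variable $y=(x-x_0)/\rho$. Define
\[
\mathcal A=\{2<|y|<3\},\qquad \G^\rho G(t)=i\int_0^\infty e^{i\tau\Delta_y}G(t-\rho^2\tau)\dd\tau .
\]
Suppose that $h\in C_c^\infty(\R^d)$ and that $g_\rho(t)$ is bounded and Lipschitz, uniformly in $\rho$. By \eqref{eq:disp} and dominated convergence,
\begin{equation}\label{eq:newton}
\G^\rho[g_\rho h]=g_\rho(t)\,(-\Delta)^{-1}h+o(1)\quad\text{in }L^\infty_tZ .
\end{equation}
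We write $\Phi=(-\Delta)^{-1}\kappa$. For $|y|>1$ we have $\Phi=c_0|y|^{2-d}$ with $c_0>0$.

\begin{lemma}\label{lem:bump}
On $\R\times B(x_0,r)$ we can write $U_\rho=U^0+U^1$, with the following properties.
\begin{enumerate}
\item All derivatives of $U^0$ in $(t,x)$ are bounded uniformly in $\rho$, and converge pointwise to those of $U$.
\item In the variable $y$, $U^1=\delta\,\G^\rho[\kappa f(U^0)]+O(\delta\rho^3)$ in $L^\infty_tL^1(|y|<4)$.
\item $|U^1|\lesssim\delta$ for $y\in\mathcal A$ and all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G=\rho^m\kappa(y)f(U_\rho)$, $U^1=\G_+G$ and $U^0=U_\rho-U^1$. By Lemma \ref{lem:nonlinear},
\begin{equation}\label{eq:crude}
\|U^1\|_{L^\infty_tZ}\lesssim\rho^m\qquad\text{in the variable }x .
\end{equation}
The function $U^0$ is free on $B(x_0,2r)$. We claim that it is also one-sided there.

Let $\theta\in C_c^\infty((-\infty,0))$. By Proposition \ref{prop:onesided}, $\theta(D_t)U_\rho$ vanishes for $\rho<|x-x_0|<2r$. Hence
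\[
z=\ind_{B(x_0,r)}\theta(D_t)U_\rho
\]
solves $(D_t-\Delta)z=\theta(D_t)G$ on all of $\R\times\R^d$. It is bounded in $L^1\cap L^2$, so $e^{-it\Delta}z(t)\wto0$ by dispersion. By \eqref{eq:reduced}, $z=\G_+\theta(D_t)G=\theta(D_t)U^1$. Thus $\theta(D_t)U^0=0$ on $B(x_0,2r)$, as claimed. Part (i) now follows from Lemma \ref{lem:smooth}(ii), \eqref{eq:crude} and the weak convergence of $U_\rho$.

Rescaling the definition of $U^1$ gives $U^1=\delta\,\G^\rho[\kappa f(U_\rho)]$. By \eqref{eq:crude}, the norm of $U^1(t)$ in $L^{r_1'}(|y|<1)$ is $O(\rho^{m-d})=O(\rho^3)$. Since $U^0$ is bounded,
\[
|f(U_\rho)-f(U^0)|\lesssim|U^1|+|U^1|^{p+1}.
\]
The condition $r_1'>p+2$ means that $(p+1)r_1<r_1'$. Therefore $\kappa(f(U_\rho)-f(U^0))=O(\rho^3)$ in $L^\infty_tY$, in the variable $y$. This proves (ii).

Finally, $U^1=U_\rho-U^0$ is free and one-sided on $\{1<|y|<4\}$, and it is $O(\delta)$ in $L^\infty_tL^1(|y|<4)$ by (ii). Lemma \ref{lem:smooth}(ii), applied on balls of radius $\rho$, gives (iii).
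\end{proof}

Set $q_\rho(t)=U^0(t,x_0)$ and $q(t)=U(t,x_0)$. Then $q_\rho\to q$ boundedly and pointwise. Since $f(U^0)=f(q_\rho)+O(\rho)$ for $|y|<4$, Lemma \ref{lem:bump} and \eqref{eq:newton} give
\begin{equation}\label{eq:leading}
U^1=\delta\bigl(f(q_\rho)\Phi+o(1)\bigr)\quad\text{in }L^\infty_tL^1(\mathcal A).
\end{equation}

\subsection{Constraints produced by a bump}

Let $N=m+3$ and
\[
H_n(z)=z^{N+1}|z|^{np}\qquad(z\in\C,\ n=0,1,2,\dots).
\]
The function $H_n$ is smooth away from $0$ and homogeneous of degree larger than $N$, so $H_n\in C^N(\C)$. By Euler's identity, its real differential satisfies
\begin{equation}\label{eq:euler}
\mathrm dH_n(z)[f(z)]=(N+1+np)H_{n+1}(z).
\end{equation}

\begin{lemma}\label{lem:step}
Suppose that $H_n(U_\rho(\cdot,x_0+\rho y))\in H^\infty_+$ for all $y\in\mathcal A$ and all $\rho$. Then $H_{n+1}(q)\in H^\infty_+$.
\end{lemma}

\begin{proof}
Since $\Phi$ is not a polynomial on $\mathcal A$, there is a real $\zeta\in C_c^\infty(\mathcal A)$ that annihilates all polynomials of degree less than $N$ and satisfies $\int\zeta\Phi\dd y=1$. By Lemma \ref{lem:bump}, uniformly on $\R\times\mathcal A$,
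\[
H_n(U_\rho)=H_n(U^0)+\mathrm dH_n(q_\rho)[U^1]+O(\delta\rho).
\]
The function $H_n(U^0)$ is bounded in $C^N$ with respect to $x$. Taylor's formula therefore gives $\int\zeta H_n(U^0)\dd y=O(\rho^N)=O(\delta\rho)$. By \eqref{eq:leading} and \eqref{eq:euler},
\[
\delta^{-1}\int\zeta H_n(U_\rho)\dd y=(N+1+np)H_{n+1}(q_\rho)+o(1),
\]
uniformly in $t$. The left side belongs to $H^\infty_+$, and so does its bounded pointwise limit.
\end{proof}

The next lemma will control the phase. It uses the quadrupole term in the expansion of $|U_\rho|^2$.

\begin{lemma}\label{lem:phase}
Suppose that $|U_\rho(\cdot,x_0+\rho y)|$ is static for all $y\in\mathcal A$ and all $\rho$. Then $|q|$ is static. Moreover, $\Rea\bigl(\overline U\,P(\nabla)U\bigr)(\cdot,x_0)$ is static for every real harmonic quadratic form $P$.
\end{lemma}

\begin{proof}
On $\R\times\mathcal A$ we have $U_\rho=q_\rho+O(\rho)$. Hence $|q_\rho(t)|=|q_\rho(0)|+O(\rho)$ uniformly in $t$, and $|q|$ is a constant. If this constant is zero, there is nothing more to prove.

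Otherwise $|U^0|$ is bounded below on $\R\times B(x_0,r')$ for some fixed $r'>0$ and all small $\rho$. Thus $f(U^0)$ is smooth there, with uniform bounds. For $|y|<4$, expand
\[
U^0=e_0+\rho e_1+\rho^2e_2+O(\rho^3),\qquad f(U^0)=g_0+\rho g_1+\rho^2g_2+O(\rho^3).
\]
Here $e_j$ and $g_j$ are homogeneous polynomials of degree $j$ in $y$, whose coefficients are uniformly bounded and Lipschitz in $t$.

Choose a real $\zeta_0\in C_c^\infty((2,3))$ such that
\[
\int\zeta_0(s)s^5\dd s=1,\qquad\int\zeta_0(s)s^l\dd s=0\quad(0\le l\le d+m+5,\ l\ne5),
\]
and put $\zeta(y)=P(y)\zeta_0(|y|)$. Then $\zeta$ annihilates every homogeneous polynomial of degree $j\le m+4$. For $j\le1$ this follows from orthogonality on the sphere. For $j\ge2$ the radial integral is the moment of order $d+1+j\ge6$. Consequently $\int\zeta|U^0|^2\dd y=O(\rho^{m+5})=O(\delta\rho^3)$. By Lemma \ref{lem:bump},
\begin{equation}\label{eq:quad}
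\int\zeta|U_\rho|^2\dd y=2\delta\Rea\sum_{i+j\le2}\rho^{i+j}\int\zeta\,\overline{e_i}\,\G^\rho[\kappa g_j]\dd y+O(\delta\rho^3).
\end{equation}

The term with $i+j=0$ vanishes because $\G^\rho[\kappa g_0]$ is radial. The terms with $i+j=1$ vanish by parity. In the terms with $i+j=2$, we may replace $\G^\rho$ by $(-\Delta)^{-1}$ with error $o(1)$, by \eqref{eq:newton}.

If $h$ is a homogeneous harmonic polynomial of degree $\ell$, then $(-\Delta)^{-1}(\kappa h)=c_\ell h|y|^{2-d-2\ell}$ for $|y|>1$. The radial part of $g_2$ contributes nothing. Therefore the terms $(i,j)=(2,0),(1,1),(0,2)$ involve the moments of $\zeta_0$ of orders $5$, $3$ and $1$, respectively. Only the first survives. The integral of $Pe_2$ over the unit sphere is a fixed positive multiple of $P(\nabla)U^0(t,x_0)$, so \eqref{eq:quad} becomes
\[
\frac1{\delta\rho^2}\int\zeta|U_\rho|^2\dd y=c\,|q_\rho|^p\Rea\bigl(\overline{U^0}\,P(\nabla)U^0\bigr)(t,x_0)+o(1),\qquad c>0 .
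\]
The left side is static. We conclude by letting $\rho\to0$.
\end{proof}

\subsection{The exceptional coefficients are nowhere dense}

For $t_1,t_2\in\R$ and $\varphi_1,\varphi_2\in L^2$, set
\begin{equation}\label{eq:Lambda}
\Lambda(U)=\det\bigl(\langle U(t_i),\varphi_j\rangle\bigr)_{i,j=1,2}.
\end{equation}
This functional vanishes on standing waves and is continuous under the convergence in Lemma \ref{lem:compact}. Given $L\ge1$, let $\N(k)$ be the set of nonradiating solutions for $k$, with power in $\mathcal P$, such that
\[
\|U\|_{L^\infty_tH^1}\le L,\qquad|\Lambda(U)|\ge1/L .
\]

\begin{proposition}\label{prop:nowhere}
If $\K$ is admissible, then $\mathcal B=\{k\in\K:\N(k)\ne\emptyset\}$ is closed and nowhere dense in $\K$.
\end{proposition}

\begin{proof}
The set $\mathcal B$ is closed by Lemma \ref{lem:compact}. Suppose that it has an interior point. Then it has an interior point $k_0$ with the property in Definition \ref{def:adm}, for some ball $D$.

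After shrinking $D$, all smooth real functions supported in $\overline D$ belong to $X$. This inclusion is continuous by the closed graph theorem. Hence there are $m_0$ and $\eta>0$ such that
\[
k_0+\chi\in\mathcal B\quad\text{whenever}\quad0\le\chi\in C_c^\infty(D),\quad\|\chi\|_{C^{m_0}}<\eta .
\]
Fix $m=\max\{m_0+1,d+3\}$ and $N=m+3$.

Let $\mathcal C$ be the set of coefficients $k_0+\chi$ with $\|\chi\|_{C^{m_0}}<\eta$, where $\chi$ is a finite, possibly empty, sum of bumps $\rho_i^m\kappa((x-x_i)/\rho_i)$ with disjoint supports in $D$. For $k\in\mathcal C$, put $D_k=D\setminus\supp\chi$. Then $\mathcal C\subset\mathcal B$ and $D_k\subset\Omega_k$. Moreover, if $k\in\mathcal C$ and $x_1,\dots,x_J\in D_k$ are distinct, then the coefficient $k_\rho$ in \eqref{eq:krho} belongs to $\mathcal C$ for all small $\rho$.

\medskip\noindent\textit{Step 1: the induction.}
We claim that, for every $n\ge0$ and every $k\in\mathcal C$, there exists $U\in\N(k)$ such that
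\begin{equation}\label{eq:Pn}
H_j(U(\cdot,x))\in H^\infty_+\qquad\text{for all }0\le j\le n\text{ and }x\in D_k .
\end{equation}
For $n=0$ this follows from Proposition \ref{prop:onesided}, because $H^\infty_+$ is an algebra.

Assume the claim for $n$. Fix $k\in\mathcal C$ and a dense sequence $(x_i)$ of distinct points of $D_k$. Given $J$, apply the claim to $k_\rho$ and let $\rho\to0$. By Lemma \ref{lem:compact}, we obtain a limit $U_J\in\N(k)$. It satisfies \eqref{eq:Pn} away from $x_1,\dots,x_J$, and hence on all of $D_k$ by continuity. Lemma \ref{lem:step} gives in addition
\[
H_{n+1}(U_J(\cdot,x_i))\in H^\infty_+\qquad(1\le i\le J).
\]
Now let $J\to\infty$ and use Lemma \ref{lem:compact} again. The limit belongs to $\N(k)$ and, by continuity in $x$, satisfies \eqref{eq:Pn} with $n+1$ in place of $n$.

\medskip\noindent\textit{Step 2: the modulus is static.}
Let $k\in\mathcal C$. Letting $n\to\infty$, we find $U\in\N(k)$ that satisfies \eqref{eq:Pn} for all $n$. Fix $x\in D_k$ and let $q=U(\cdot,x)$. By the Weierstrass theorem,
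\[
q^{N+1}h(|q|^p)\in H^\infty_+\qquad\text{for every continuous }h .
\]
If $|q|$ were not constant, then $|q|^p$ would take two distinct positive values. Choose $h$ that vanishes near the first and is nonzero at the second. We obtain a nonzero element of $H^\infty_+$ that vanishes on an interval, which is impossible. Thus, for every $k\in\mathcal C$, some $U\in\N(k)$ has static modulus on $D_k$.

\medskip\noindent\textit{Step 3: the phase is linear in time.}
Add bumps to $k_0$ at the first $J$ points of a dense sequence in $D$, and apply Step 2 to the resulting coefficients. Let $\rho\to0$, using Lemma \ref{lem:phase}, and then let $J\to\infty$. We obtain $U\in\N(k_0)$ such that $|U|$ and all the functions $\Rea(\overline UP(\nabla)U)$ are static on $D$.

If $U$ vanishes on $\R\times D$, then Proposition \ref{prop:uc} shows that $U$ is a standing wave. Otherwise there is a ball in $D$ on which $U=\sigma(x)e^{i\vartheta(t,x)}$, with $\sigma>0$ and $\vartheta$ smooth. There,
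\[
\Rea\bigl(\overline UP(\nabla)U\bigr)=\sigma P(\nabla)\sigma-\sigma^2P(\nabla\vartheta).
\]
Hence the traceless part of $\nabla\vartheta\otimes\nabla\vartheta$ is static. Its norm is $(1-\frac1d)^{1/2}|\nabla\vartheta|^2$, so $|\nabla\vartheta|$ is static as well. The free equation gives
\[
\partial_t\vartheta=\frac{\Delta\sigma}\sigma-|\nabla\vartheta|^2=:\omega(x).
\]
Thus $\nabla\vartheta(t)=\nabla\vartheta(0)+t\nabla\omega$. This vector has constant length, so $\nabla\omega=0$. By Proposition \ref{prop:uc}, $U$ is again a standing wave.

In both cases $\Lambda(U)=0$, which contradicts $U\in\N(k_0)$.
\end{proof}

\section{Kinetic-energy localization}\label{sec:kinetic}

In this section $p$ is fixed, $k$ is any coefficient with $\|k\|_w<\infty$, and
\begin{equation}\label{eq:strong}
\beta>\frac12,\qquad\beta+\frac{dp}2>\frac32 .
\end{equation}
Let $u$ be a bounded solution on $[0,\infty)$, and let $v$ and $F=kf(u)$ be as in Proposition \ref{prop:limits}. Implicit constants may depend on $u$ and $k$. Our goal is the following.

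\begin{proposition}\label{prop:kinetic}
If $t_n\to\infty$ and $v(t_n)\wto\phi$ in $H^1$, then $\nabla v(t_n)\to\nabla\phi$ in $L^2$. If $d\ge5$ and $\beta+\frac{dp}2>2$, then $v(t_n)\to\phi$ in $H^1$.
\end{proposition}

We begin with an incoming/outgoing estimate. It is a variant of the nonradial decomposition in \cite[Section 4]{L26}, and the idea goes back to Enss \cite{E78}.

\begin{lemma}\label{lem:inout}
Let $z\in L^\infty_tL^2$ solve $(D_t-\Delta)z=G\in L^\infty_tY$ on $[0,\infty)$, and suppose that $e^{-it\Delta}z(t)\wto0$ as $t\to\infty$. Set $G=0$ for $t<0$. For $\nu>0$ and $R,T,t\ge0$,
\begin{align*}
\|P_\nu z(t)\|_{L^2(|x|>R)}\lesssim{}&I_\nu(t)+\|G\|_{\mathsf N([t-T,t+T])}+\frac{\nu^{a_1-2}}{1+\nu R}\|G\|_{L^\infty_tY}\\
&+\bigl\|\ind_{|y|>(R+\nu|\tau|)/4}\,G(t+\tau,y)\bigr\|_{L^2_\tau(|\tau|>T;\,L^{2_*}_y)} .
\end{align*}
Here $I_\nu(t)\lesssim\|P_\nu z(0)\|_{L^2}$, and $I_\nu(t)\to0$ as $t\to\infty$.
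\end{lemma}

\begin{proof}
Using a finite angular partition of unity, write $P_\nu=\sum_jP_{\nu,j}$, where the symbol of $P_{\nu,j}$ is supported within angle $\pi/6$ of a unit vector $n_j$. Put
\[
\Pi_j^\pm=\ind_{\{|x|>R,\ \pm x\cdot n_j>0\}}P_{\nu,j}.
\]
For $\tau\ge0$, the kernel of $\Pi_j^\pm e^{\mp i\tau\Delta}$ is an oscillatory integral whose phase has gradient $x-y\pm2\tau\xi$. On its support, the angle between $x$ and $\pm\xi$ is at most $2\pi/3$. Therefore $|x\pm2\tau\xi|\ge\frac12(|x|+\nu\tau)$.

If $|y|\le(R+\nu\tau)/4$, the gradient has length at least $\frac14(|x|+\nu\tau)$. Integration by parts then bounds the kernel by $C_l\nu^d(1+\nu|x|+\nu^2\tau)^{-l}$ for every $l$. By H\"older's inequality,
\begin{equation}\label{eq:kernel}
\bigl\|\Pi_j^\pm e^{\mp i\tau\Delta}\ind_{|y|\le(R+\nu\tau)/4}\,g\bigr\|_{L^2}\lesssim\nu^{a_1}(1+\nu R+\nu^2\tau)^{-2}\|g\|_{L^{r_1}} .
\end{equation}

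Apply $\Pi_j^+$ to $z=\G_-G$, and apply $\Pi_j^-$ to Duhamel's formula from time $0$. In both integrals, the part $\tau\le T$ is bounded by the dual Strichartz estimate. For $\tau>T$, use \eqref{eq:kernel} on the region $|y|\le(R+\nu\tau)/4$ and the endpoint dual Strichartz estimate on its complement. The remaining term is at most
\[
I_\nu(t)=\sum_j\bigl\|\ind_{x\cdot n_j<0}P_{\nu,j}e^{it\Delta}z(0)\bigr\|_{L^2}\lesssim\|P_\nu z(0)\|_{L^2}.
\]
If $z(0)\in C_c^\infty$, it tends to zero by \eqref{eq:kernel} with $R=0$. The general case follows by density.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kinetic}]
\textit{Step 1: estimates on the potential.}
Let $A=w|g|^p$, with $g$ in a bounded subset of $H^1$. Since $\frac bd+\frac p{2^*}<\frac2d$, the function $A$ is bounded in $L^r(|x|\le1)$ for some $r>d/2$. There are also $s\in(\frac d2,d]$ and $\gamma>\frac12$ such that
\[
\|A\|_{L^s(|x|>R)}\lesssim R^{-\gamma}\qquad(R\ge1).
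\]
Indeed, if $p\ge2/d$, take $\frac1s=\max\{\frac1d,\frac p{2^*}\}$ and $\gamma=\beta$. If $p<2/d$, take $s=d$ and $\gamma=\beta+\frac{dp}2-1$. In both cases $\gamma>\frac12$ by \eqref{eq:strong}.

Now let $g$ depend on time, with a uniform bound. H\"older's inequality gives, for some $\mu>0$, all intervals with $|I|\le1$ and all $R\ge1$,
\begin{equation}\label{eq:A}
\|Az\|_{\mathsf N(I)}\lesssim|I|^\mu\|z\|_{\mathsf S(I)},\qquad\|Az\|_{L^{2_*}(|x|>R)}\lesssim R^{-\gamma}\|z\|_{L^2\cap L^{2^*}} .
\end{equation}

\medskip\noindent\textit{Step 2: spatial localization.}
By \eqref{eq:A}, $\|F(t)\|_{L^{2_*}(|x|>R)}\lesssim R^{-\gamma}$. Lemma \ref{lem:inout}, with $z=v$ and $T=0$, gives for fixed $\nu$ and $R\ge4$
\[
\limsup_{t\to\infty}\|P_\nu v(t)\|_{L^2(|x|>R)}\lesssim_\nu R^{-1}+R^{\frac12-\gamma}.
\]
Together with local compactness, this shows that $P_\nu v(t_n)\to P_\nu\phi$ in $L^2$ for every $\nu$.

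\medskip\noindent\textit{Step 3: frequency decay.}
Let $\nu\ge16$ and $h=\nu^{-2}$, and write $\delta_hu(t)=u(t+h)-u(t)$. Since $u$ is bounded in $H^1$ and Lipschitz in $H^{-1}$, we have $\|\delta_hu\|_{L^\infty_tL^2}\lesssim\nu^{-1}$. Moreover,
\[
|\delta_hF|\lesssim w\bigl(|u(t+h)|^p+|u(t)|^p\bigr)|\delta_hu| .
\]
The Strichartz estimates and \eqref{eq:A}, used on short intervals, give $\|\delta_hu\|_{\mathsf S(I)}\lesssim\nu^{-1}$ whenever $|I|\le1$.

Apply Lemma \ref{lem:inout} with $z=\delta_hv$, $G=\delta_hF$, $R=0$ and $T=\nu^{-1/2}$. Split the range $|\tau|>T$ into unit intervals and use \eqref{eq:A}. We obtain
\begin{align*}
\|P_\nu\delta_hv(t)\|_{L^2}\lesssim{}&\|P_\nu\delta_hv(0)\|_{L^2}+\nu^{-1-\mu/2}+\nu^{a_1-2}\\
&+\nu^{-1}\Bigl(\sum_{n\ge0}(\nu^{1/2}+\nu n)^{-2\gamma}\Bigr)^{1/2}.
\end{align*}
On the other hand, Duhamel's formula and Bernstein's inequality give
\[
P_\nu\delta_hv(t)=(e^{ih\Delta}-1)P_\nu v(t)+O_{L^2}(\nu^{a_1-2}).
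\]
On the support of the symbol of $P_\nu$ we have $\frac14\le h|\xi|^2\le4$, so $|e^{-ih|\xi|^2}-1|\approx1$ there. Since $a_1<1$, there is $\epsilon>0$ such that
\[
\sup_{t\ge0}\|P_\nu v(t)\|_{L^2}\lesssim\nu^{-1-\epsilon}+\|P_\nu v(0)\|_{L^2}\qquad(\nu\ge16).
\]
Thus the high-frequency tails of $\nabla v(t)$ are uniformly small in $L^2$. The low-frequency tails satisfy $\|\nabla P_{\le\nu}v(t)\|_{L^2}\lesssim\nu$. With Step 2, this proves the first assertion.

\medskip\noindent\textit{Step 4: low frequencies.}
Suppose that $d\ge5$ and $\beta+\frac{dp}2>2$. Then \eqref{eq:r} holds for some $r>1$ with $a=d(\frac1r-\frac12)>2$, so $F\in L^\infty_tL^r$. Following the double Duhamel argument of \cite{T07}, we pair the two formulas in \eqref{eq:v}. The term containing $v(0)$ tends to zero because $e^{-it\Delta}v(t)\wto0$. Bernstein's inequality and the dispersive estimate yield
\[
\limsup_{t\to\infty}\|P_{\le\nu}v(t)\|_{L^2}^2\lesssim\int_0^\infty\!\!\int_0^\infty\min\{\nu^{2a},(\tau+\tau')^{-a}\}\dd\tau\dd\tau'\lesssim\nu^{2a-4}.
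\]
The right side tends to zero as $\nu\to0$, which proves the second assertion.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Consider the countably many sets $\mathcal B$ of Proposition \ref{prop:nowhere} obtained as follows. The interval $\mathcal P$ runs through our countable cover of the range of $p$, and $L$ is a positive integer. In \eqref{eq:Lambda}, the times $t_i$ are rational and the $\varphi_j$ belong to a countable dense subset of $L^2$. By Baire's theorem, the complement $\K^*$ of the union of these sets is a dense $G_\delta$ in $\K$.

Let $k\in\K^*$, and let $U$ be a nonradiating solution with any power allowed by \eqref{eq:range}. Then all the chosen determinants vanish. By continuity, $U(t_1)$ and $U(t_2)$ are linearly dependent for all $t_1,t_2$. If $U\ne0$, conservation of mass gives $U(t)=c(t)\phi$ with $|c|=1$. The equation becomes
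\[
\frac{D_tc}c\,\phi=\Delta\phi+kf(\phi).
\]
Hence $D_tc/c$ is a constant, which is real because $|c|=1$. Thus $U$ is a standing wave.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:resolution}]
Let $u_+$ and $v$ be as in Proposition \ref{prop:limits}, and let $\Gamma$ be the set of weak $H^1$ limit points of $v(t)$ as $t\to\infty$. This set is bounded. By Proposition \ref{prop:limits} and Theorem \ref{thm:rigidity}, it consists of standing-wave profiles.

Fix $q\in(2,2^*)$. Let $\|\cdot\|_*$ be the norm of $H^1$ under the hypotheses of (iii), the norm of $L^q\cap\dot H^1$ if only those of (ii) hold, and the norm of $L^q$ otherwise. By Propositions \ref{prop:limits} and \ref{prop:kinetic}, every sequence $v(t_n)$ with $t_n\to\infty$ has a subsequence that converges in $\|\cdot\|_*$ to a point of $\Gamma$. Hence the distance from $v(t)$ to $\Gamma$ tends to zero, and we can choose $\phi(t)\in\Gamma$ with $\|v(t)-\phi(t)\|_*\to0$. The other values of $q$ follow by interpolation.

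It remains to identify the energy and the mass. Suppose that $v(t_n)\wto\phi\in\Gamma$. Since $e^{-it\Delta}v(t)\wto0$ in $H^1$,
\begin{align*}
\|\nabla u(t_n)\|_{L^2}^2&=\|\nabla v(t_n)\|_{L^2}^2+\|\nabla u_+\|_{L^2}^2+o(1),\\
M(u)&=M(v(t_n))+M(u_+)+o(1).
\end{align*}
Also $u(t_n)\wto\phi$, so $\int k|u(t_n)|^{p+2}\to\int k|\phi|^{p+2}$ by Lemma \ref{lem:nonlinear} with $r=2_*$. The identities in (ii) and (iii) now follow from Proposition \ref{prop:kinetic} and the conservation laws.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sub}]
We have $w\le|x|^{-b}+1$. By the Gagliardo--Nirenberg inequality and its weighted version (see \cite{GS08}),
\[
\int|k||u|^{p+2}\dd x\lesssim_{M(u)}\|\nabla u\|_{L^2}^{b+dp/2}+\|\nabla u\|_{L^2}^{dp/2}.
\]
Both exponents are smaller than $2$, so the conservation laws bound the $H^1$ norm. We apply Theorem \ref{thm:resolution} to $u(t)$ and to $\overline{u(-t)}$.
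\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
Here $\beta+\frac{dp}2=\beta+2-b$. Choose $\beta<b$ close to $b$. Then \eqref{eq:range} holds, and so does \eqref{eq:strong} if $b>\frac12$.

For each $n$, the coefficients $|x|^{-b}a\in\K_R$ with $a>0$ on $|x|\le n$ form an open dense subset of $\K_R$. By Baire's theorem, the strictly positive elements of $\K_R^*$ are dense in $\K_R$. In particular they approximate $|x|^{-b}\in\K_R$, and convergence in $X_{b,\beta}$ implies convergence of $a$ in $C^\infty_{\rm loc}$. Multiplying $a$ by a function that tends to zero at infinity is not needed for the argument, but we must check that $a$ can be taken bounded. To this end, replace $\K_R$ by its closed subset $\{a\le2\}$. The compactly supported elements with $\sup a<2$ are dense in this subset, and adding to them a sufficiently small $\chi\ge0$ keeps them in it. Only such small $\chi$ were used in the proof of Proposition \ref{prop:nowhere}, so Theorems \ref{thm:rigidity} and \ref{thm:resolution} hold for this class, and the preceding density argument is unchanged.

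For the resulting coefficients, a maximal solution that satisfies neither (i) nor (ii) is forward-global and bounded. Theorem \ref{thm:resolution} then gives (iii).
\end{proof}

\end{document}
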